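\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\fil}{fill}

\title{Uncrossed Walks and an $O(n^{1/4}\log n)$-Approximation\\ for Node-Disjoint Paths in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time $O(n^{1/4}\log n)$-approximation for maximum node-disjoint paths in planar graphs. The best previous ratio was $\tilde O(n^{9/19})$, and $O(n^{1/4}\log n)$ was known for grids. We also show how to route $\Omega(\sqrt{\OPT}/\log n)$ demands in any planar graph, where the previous guarantee was $\OPT^{1/19}/\mathrm{polylog}\,n$.

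Our starting point is the theorem of Chekuri, Naves, Poremba and Shepherd that uncrossed multiflows can be rounded with constant loss. We extend it to walks of constant load that are only homotopic to disjoint curves. This separates the topology of a routing from its use of capacity. We choose the demands by looking at cyclic orders around clusters of terminals, route them on walks that may cross freely, and then uncross and round.
\end{abstract}

\section{Introduction}

An instance of {\em maximum node-disjoint paths} (MNDP) consists of an undirected $n$-node graph $G$ and a set of node pairs called {\em demands}. A {\em routing} is a set of node-disjoint paths, each joining the two ends of a demand. The goal is to find a largest routing, whose size we denote by $\OPT$.

A greedy algorithm achieves ratio $O(\sqrt n)$ \cite{KS}. Rounding the multiflow relaxation cannot do better even in a grid, because fractional paths may cross and disjoint paths may not. Chuzhoy and Kim \cite{CK} bypassed the relaxation and obtained ratio $O(n^{1/4}\log n)$ for grids. For general planar graphs, Chuzhoy, Kim and Li \cite{CKL} obtained $\tilde O(n^{9/19})$, and showed how to route $\OPT^{1/19}/\mathrm{polylog}\,n$ demands. To our knowledge neither planar bound has been improved since 2016. This leaves two questions.

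\begin{question}\label{q:ratio}
Can the ratio known for grids be achieved in every planar graph?
\end{question}

\begin{question}\label{q:opt}
Can one efficiently route about $\sqrt{\OPT}$ demands in every planar graph?
\end{question}

We answer both positively. The algorithms below are randomized, run in polynomial time, and succeed with high probability.

\begin{theorem}\label{thm:ratio}
MNDP has an $O(\sqrt{w}\log n)$-approximation in planar graphs of treewidth $w$. In particular, it has an $O(n^{1/4}\log n)$-approximation in all planar graphs.
\end{theorem}

\begin{theorem}\label{thm:sqrt}
In any planar instance one can find a routing of size $\Omega(\sqrt{\OPT}/\log n)$.
\end{theorem}

These results do not determine the approximability of planar MNDP. Under the randomized Exponential Time Hypothesis the known hardness factor is $n^{\Omega(1/(\log\log n)^2)}$ \cite{CKN}. On grids we match the ratio of \cite{CK} but do not improve it.

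The main tool comes from Chekuri, Naves, Poremba and Shepherd \cite{CNPS}. They remove crossings from a planar flow by exchanging subpaths, which leaves the loads unchanged. They then colour the uncrossed paths with a number of colours linear in the load, so that each colour class is a routing. They apply this to instances whose demands fit into faces. We apply it to walks that we construct in suitable homotopy classes (Theorem~\ref{thm:uncross}), and so need no assumption on the demands.

Suppose we aim for $m$ paths. We group the terminals into discs, called holes, each surrounded by $m$ disjoint rings. After an optimal routing is thinned by a factor $O(m\log n)$, it becomes a plane multigraph on the holes, with a rotation that the algorithm can compute without knowing the routing. A greedy algorithm then finds a large star-like piece of this kind. To route it, we give the $i$th demand the $i$th ring of every hole and the $i$th of $m$ lanes between neighbouring holes. These walks cross, since lanes cross rings. But they have constant load and are homotopic to disjoint curves.

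\subsection{Organization of the Paper}
Section~\ref{sec:uncross} proves the rounding theorem for walks. Section~\ref{sec:holes} constructs the holes. Section~\ref{sec:select} selects the demands and Section~\ref{sec:route} routes them. Section~\ref{sec:main} proves Theorems~\ref{thm:ratio} and~\ref{thm:sqrt}.

\subsection{Related Work}
The closest work is \cite{CKL}. It encloses terminals in short curves, surrounds them with concentric cycles, and treats far-apart terminals separately from terminals near one or two faces. Our anchors and rings play the roles of its enclosures and shells. For grids with all sources on the boundary, a subpolynomial ratio is known \cite{CKN2}. Constant ratios are known when the graph together with its demand edges is planar \cite{STV}, and for the pairwise-planar instances of \cite{CNPS}. Robertson and Seymour \cite{RS7} showed that sufficiently spread-out terminals can be linked in any topologically feasible way, but with at least exponential bounds.

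We borrow several other ideas. The colouring bound used in \cite{CNPS} is due to Fox and Pach \cite{FP}, and its proof is a sampling argument in the style of Clarkson and Shor \cite{CS}. Removing bigons between curves is classical \cite{HS}. The orientation in Section~\ref{sec:light} is that of a tangle \cite{RS10}. The clustering is that of Miller, Peng and Xu \cite{MPX}, analysed through margins as in \cite{Fil}. The greedy selection is Spieksma's \cite{Sp}. The lanes use the planar thin trees of Oveis Gharan and Saberi \cite{OS}. Passing all paths by all terminals in parallel goes back to Cutler and Shiloach \cite{CuS}; see also \cite{PW,CK}.

\section{Uncrossed Walks}\label{sec:uncross}

\subsection{Preliminaries}
We attach a new degree-one node to each end of each demand, and move the demand to these two nodes, its {\em terminals}. This changes neither $\OPT$ nor the order of $\log n$. We draw $G$ on the oriented sphere. A subset of the sphere {\em contains a demand} if it contains a path of $G$ joining the terminals of a demand.

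For connected $G$, let $G^+$ be obtained by placing a {\em face node} in each face and joining it to every corner of that face. All faces of $G^+$ are triangles. It may have parallel edges, and we allow cycles of length two. Distances $d(\cdot,\cdot)$ and balls $B(c,r)$ refer to $G^+$. We use the standard fact that, in a triangulation, a node set that avoids two connected node sets and separates them contains a cycle separating them.

\subsection{Uncrossing and Colouring}

\begin{definition}[Separable Walks]
Let $W_1,\dots,W_m$ be walks in $G$ joining distinct demands. For each of their terminals, remove from the sphere a small open disc whose boundary touches $G$ only at that terminal. Call the resulting surface $\Sigma$. The walks are {\em separable} if they are homotopic in $\Sigma$, with fixed ends, to pairwise disjoint curves. Their {\em load} is the largest total number of visits to a node.
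\end{definition}

\begin{theorem}\label{thm:uncross}
Given $m$ separable walks of load at most $\rho\ge2$, one can find in polynomial time a routing of size at least $m/(6e\rho+1)$ within their union.
\end{theorem}

\begin{proof}
Widen the nodes of $G$ into discs and its edges into channels. Draw the walks as curves in general position, with polynomially many crossings, all inside node discs.

Suppose two different curves cross. Take lifts to the universal cover of $\Sigma$ that cross. These lifts have distinct ends on the boundary and are homotopic to disjoint curves, so they cross an even number of times. Hence the two curves have two crossings between which their portions are homotopic. Exchange these portions and round off the corners. This preserves the homotopy classes and the load. It lowers the total number of crossings, self-crossings included, by two. We can find the two crossings by trying all pairs, since testing homotopy in $\Sigma$ is a word problem in a free group. After polynomially many exchanges, different curves are disjoint.

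Call two curves {\em adjacent} if they visit a common node disc, and let $a$ be the number of adjacent pairs. We bound $a$ as in \cite{FP,CNPS}. Sample each curve independently with probability $1/\rho$. Join two sampled curves if some node disc is visited by both and by no other sampled curve. The curves are disjoint connected sets, and each join can be drawn inside its own node disc. So the resulting graph is planar, and has at most $3m/\rho$ edges in expectation. An adjacent pair is joined with probability at least $\rho^{-2}(1-1/\rho)^{\rho-2}\ge 1/(e\rho^2)$. Thus $a\le 3e\rho m$.

The minimum-degree greedy algorithm now finds $m/(6e\rho+1)$ pairwise non-adjacent curves. Their walks are node-disjoint, and we shortcut them to paths.
\end{proof}

\section{Decomposition into Holes}\label{sec:holes}

In Sections~\ref{sec:holes}--\ref{sec:route}, $G$ is connected and has at least one demand. Let $N=n^{O(1)}$ be an upper bound on $|V(G^+)|$. Fix an integer $1\le m\le n$, and set
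\[
q=25m,\qquad \kappa=4m+4,\qquad \lambda=\kappa+2q,\qquad R=\lambda+1+\lceil 20\lambda\ln(50N)\rceil .
\]
Thus $R=O(m\log n)$. A set $S\subseteq V(G)$ is {\em splitting} if two components of $G-S$ each contain a demand. These three sections lead to the following result, proved in Section~\ref{sec:main}.

\begin{proposition}\label{prop:main}
A randomized polynomial-time algorithm returns either a splitting set of at most $2R+1$ nodes or a nonempty routing. With high probability, if it returns a routing then its size is $\Omega(\min\{m,\OPT/(R\log n)\})$.
\end{proposition}

\subsection{Light Sides and Slices}\label{sec:light}

For each node $c$ of $G^+$, fix a breadth-first tree $\tau_c$ rooted at $c$. A nonempty set $X\subseteq B(c,R)$ is {\em $c$-closed} if it contains the root path of each of its nodes. Then $\tau_c$ restricts to a spanning tree of $G^+[X]$, whose fundamental cycles have at most $2R+1$ nodes.

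Let $\varphi$ be a face of $G^+[X]$ with boundary walk $x_1,\dots,x_\ell,x_{\ell+1}=x_1$. The {\em slice} $\sigma_j$ consists of the root paths of $x_j$ and $x_{j+1}$ and, if the edge $x_jx_{j+1}$ is not in $\tau_c$, the closed side of its fundamental cycle that avoids $\varphi$. The non-tree edges form a spanning tree of the dual, so the slices cover the complement of $\varphi$. They occur in order around $\tau_c$. Hence $\sigma_1\cup\dots\cup\sigma_{j-1}$ meets $\sigma_j\cup\dots\cup\sigma_\ell$ only in the root paths of $x_1$ and $x_j$.

\begin{lemma}\label{lem:light}
In polynomial time we can do one of the following.
\begin{enumerate}
\item Find a splitting set of at most $2R+1$ nodes.
\item Certify that $\OPT\le 6R+6$.
\item Choose for every $c$ a node $\infty_c\notin B(c,R)$ such that, for every fundamental cycle of $\tau_c$ in $G^+[B(c,R)]$, the open side containing $\infty_c$ contains a demand and the other open side does not.
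\end{enumerate}
\end{lemma}

\begin{proof}
Inspect all these cycles. If both open sides of one contain a demand, its nodes in $G$ form a splitting set. If neither does, then $\OPT\le 2R+1$. Otherwise each cycle has one {\em heavy} open side, which contains a demand, and one {\em light} open side, which does not.

Fix $c$ and orient each edge of the dual spanning tree towards the heavy side. No face has two outgoing edges, since the heavy side of one cycle would then lie in the light side of the other. So all edges point towards one face $\varphi$. A path of a routing cannot lie in a light side, so each slice at $\varphi$ meets at most $2R+2$ such paths. If $\varphi$ is a triangle of $G^+$, three slices contain all nodes, and $\OPT\le6R+6$. Otherwise $\varphi$ contains a node outside $B(c,R)$, which we take as $\infty_c$.
\end{proof}

From now on we assume the third outcome. For $c$-closed $X$, the {\em outer face} of $G^+[X]$ is the face containing $\infty_c$, and $\fil_c(X)$ is its complement. Every other face lies in the light side of a fundamental cycle of $G^+[X]$. We put $\fil_c(\emptyset)=\emptyset$.

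\begin{lemma}\label{lem:sweep}
If $\fil_c(X)$ contains a routing of size $k$, then we can find one of size $k/(3R+3)$ inside it.
\end{lemma}

\begin{proof}
Use the slices at the outer face. Take the least $j$ such that the undeleted part of $\sigma_1\cup\dots\cup\sigma_j$ contains a demand. Route that demand there, delete these slices, and repeat.

Consider a path of the given routing that is first hit in this step. It meets $\sigma_j$ or the root path of $x_1$. Otherwise it would lie in $\sigma_1\cup\dots\cup\sigma_{j-1}$, contrary to the choice of $j$. So each step hits at most $3R+3$ new paths, and the process continues until all are hit.
\end{proof}

\subsection{Random Cells}

Give each node $c$ of $G^+$ a shift $\delta_c=\epsilon_c+g_c$. The $\epsilon_c\in[0,1)$ are fixed and distinct. The $g_c\ge0$ are independent integers with $\Pr[g_c\ge j]=(1-\frac1{20\lambda})^j$. Define
\[
\mu_c(x)=\delta_c-d(c,x)-\max_{c'\ne c}\bigl(\delta_{c'}-d(c',x)\bigr),\qquad X_c(t)=\{x:\mu_c(x)>t\}.
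\]
The {\em margin} $\mu_c$ changes by at most $2$ along an edge. It does not decrease when $x$ moves to its parent in $\tau_c$. There are no ties, so the {\em cells} $X_c(0)$ partition $V(G^+)$. Also $d(c,x)\le\delta_c$ on $X_c(0)$. We abandon the trial if some $\delta_c>R$. Otherwise every nonempty $X_c(t)$ with $t\ge0$ is $c$-closed. Put $Z_c=\fil_c(X_c(0))$.

\begin{lemma}\label{lem:laminar}
For $c\ne c'$, either $Z_c$ and $Z_{c'}$ are disjoint or one strictly contains the other.
\end{lemma}

\begin{proof}
We may assume both cells are nonempty. Each lies in one face of the other. If both faces are outer, the fills are disjoint. If exactly one is outer, the fills are strictly nested.

Suppose neither is outer. Then there are fundamental cycles $F,F'$ in the two cells, each in the light side of the other. The closed heavy side of $F$ is connected, avoids $F'$, and contains $F$. So it lies in the light side of $F'$. This is impossible, because it contains a demand.
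\end{proof}

Thus the maximal sets $Z_c$ are disjoint and cover the nodes.

\subsection{Rings, Anchors and Holes}

Let $Z_c$ be maximal with $X_c(\kappa)\neq\emptyset$. Let $U_0$ be the union of the closed faces of $G$ that meet $G^+[X_c(\kappa)]$. For $1\le j\le m$, let $U_j$ be the union of the closed faces that meet $U_{j-1}$. The nodes of $U_m$ are within distance $2m+2$ of $X_c(\kappa)$, so they lie in $X_c(0)$.

Each $U_j$ has connected interior. Hence the component of its complement that contains $\infty_c$ is bounded by a cycle $C_j$ of $G$, called the $j$th {\em ring}. Let $D_j$ be the closed disc bounded by $C_j$ that avoids $\infty_c$. Writing $D^\circ$ for the interior of $D$, we have
\[
\fil_c(X_c(\kappa))\subseteq D_0^\circ,\qquad D_{j-1}\subseteq D_j^\circ,\qquad D_m\subseteq Z_c .
\]
Every node of $C_j$ shares a face with a node of $C_{j-1}$. So we may fix a {\em ray}: a path of $G^+$ from $C_0$ to $C_m$ that alternates between ring nodes and face nodes, with one node on each ring.

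For each terminal $v$, choose an inclusion-maximal set among the sets $\fil_a(B(a,q))$ that contain $v$. Call it the {\em anchor} of $v$. Anchors do not depend on the shifts. A terminal is {\em good} if its anchor lies in one of the open discs $D_0^\circ$. A disc $D_0$ that contains a good terminal is a {\em hole}. Different holes have disjoint discs $D_m$.

\begin{lemma}\label{lem:connected}
No set of at most $q$ nodes of $G$ outside the holes separates two holes in $G$.
\end{lemma}

\begin{proof}
Suppose $S$ does. Then $S$, together with all face nodes outside the two holes, separates them in $G^+$. So some cycle $F$ on these nodes separates them. Face nodes are non-adjacent, so $F$ has at most $2q$ nodes.

Take a node $a$ of $F$. Then $F$ lies in $G^+[B(a,q)]$. So $\fil_a(B(a,q))$ contains $F$ and the side of $F$ that avoids $\infty_a$. That side contains one of the holes. Hence this fill strictly contains the anchor of a good terminal, a contradiction.
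\end{proof}

\begin{lemma}\label{lem:good}
Fix an optimal routing. With probability at least $1/2$, either half of its paths have two good terminals, or all but $2q+1$ of its paths lie in one maximal $Z_c$.
\end{lemma}

\begin{proof}
Let $v$ be a terminal with anchor $\fil_a(B(a,q))$. Call $v$ {\em covered} if the trial is not abandoned and $G^+[B(a,q)]\subseteq\fil_c(X_c(\kappa))$ for some maximal $Z_c$.

\begin{claim}
Each terminal is covered with probability at least $0.9$.
\end{claim}
\begin{proof}
Let $\mathcal E_c$ be the event that all shifts are at most $R-\lambda$ and $Z_c$ is the maximal set containing $a$. These events are disjoint, and by the choice of $R$ their union has probability at least $0.98$.

Take an outcome in $\mathcal E_c$ and increase $g_c$ by $\lambda$. This multiplies its probability by $(1-\frac1{20\lambda})^\lambda\ge0.95$. The cell of $c$ grows and all other cells shrink, so $Z_c$ is still the maximal set containing $a$. In particular, the images of different events $\mathcal E_c$ are disjoint.

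In the new outcome, $a\in\fil_c(X_c(\lambda))$. For $t\ge2$, every edge at a node of $\fil_c(X_c(t))$ lies in $\fil_c(X_c(t-2))$. Since $\lambda-2q=\kappa$, the terminal $v$ is now covered. Finally, $0.98\cdot0.95>0.9$.
\end{proof}

By Markov's inequality, with probability at least $1/2$, half of the paths have two covered terminals. Suppose some covered terminal $v$ is not good. The complement of $D_0^\circ$ is connected, avoids $G^+[B(a,q)]$, and meets the anchor of $v$. So it lies in a non-outer face of that ball, and hence in the light side of a fundamental cycle with at most $2q+1$ nodes. Every path of the routing that avoids this cycle lies on its heavy side, which is inside $D_0\subseteq Z_c$.
\end{proof}

\section{Selecting the Demands}\label{sec:select}

\subsection{Escape Paths and Windows}

Fix a hole, built around the node $c$. Let $\tau$ be a breadth-first tree from $c$ in the part of $G^+$ drawn in $D_m$. Every node of $C_m$ has depth $O(R)$ in $\tau$, because it can be reached that quickly inside $U_m$.

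Attach to each node of $C_m$ a short {\em stub} pointing out of $D_m$. Walk clockwise around $\tau$ and the stubs, starting and ending at the stub of the node $x_0$ where the ray ends. Number the steps of this tour and call them {\em positions}. The stubs occur in the cyclic order of their nodes on $C_m$. The {\em shadow} of a node is the smallest interval of positions containing all visits to it. As an exception, the shadow of a node on the ray is the set of all positions.

An {\em escape path} of a good terminal is a path of $G$ from the terminal to $C_m$ that meets $C_m$ only in its last node, its {\em exit}. Its {\em window} is the smallest interval containing the shadows of its nodes. The window contains the stub of the exit. Escape paths with disjoint windows are node-disjoint and avoid the ray, and their exits occur in the order of their windows. A reachability computation tests whether a terminal has an escape path with window inside a given interval.

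\begin{lemma}\label{lem:ply}
In a family of node-disjoint escape paths at one hole, each position lies in $O(R)$ windows.
\end{lemma}

\begin{proof}
Consider first the stub at a node $x$. Let $\Pi$ be the path of $\tau$ from $x_0$ to $x$, which has $O(R)$ nodes. A node off $\Pi$ is visited only before this stub or only after it, according to the side of $\Pi$ on which it lies in $D_m$. No edge in $D_m$ joins the two sides. So an escape path whose window contains the stub meets $\Pi$ or the ray, and only $O(R)$ paths do.

Every window contains a stub. So a window containing any other position also contains the preceding or the following stub.
\end{proof}

\subsection{Loop Systems and Star Systems}

In the next definition, each demand comes with an escape path for each of its two terminals, both of which are good. The size of a system is its number of demands.

\begin{definition}[Loop System, Star System]
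A {\em loop system} at a hole is a set of demands with both terminals in that hole. Windows of different demands must be disjoint, and no two demands may have alternating windows.

A {\em bundle} from a hole $A$ to a hole $A'\neq A$ is a sequence of demands between them, with disjoint windows $I_1<\dots<I_b$ at $A$ and disjoint windows $J_1>\dots>J_b$ at $A'$. We call $A$ its {\em hub} and $A'$ its {\em satellite}. Its {\em span} is the smallest interval containing $I_1,\dots,I_b$. A {\em star system} is a set of bundles in which the satellites are distinct, no satellite is a hub, and bundles with the same hub have disjoint spans.
\end{definition}

\begin{lemma}\label{lem:select}
Suppose some routing has $k$ paths, each with two good terminals and not contained in any disc $D_m$. Then in polynomial time, with probability at least $1/7$, we can find loop systems at distinct holes of total size $\Omega(k/R)$, or a star system of size $\Omega(k/(R\log n))$.
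\end{lemma}

\begin{proof}
Each of these paths begins and ends with an escape path. Call the root paths in $\tau$ of its two exits its {\em legs}. Two paths {\em conflict} if they have intersecting windows at some hole, or if one meets a leg of the other. Lemma~\ref{lem:ply} gives $O(Rk)$ conflicts of the first kind. Legs have $O(R)$ nodes, so the same bound holds for the second kind. By Tur\'an's theorem there is a conflict-free set $\mathcal P$ of $\Omega(k/R)$ paths.

\begin{claim}
The multigraph $M$ on the holes with one edge for each path of $\mathcal P$ has a plane drawing in which the clockwise order at each hole is the order of the exits.
\end{claim}
\begin{proof}
Follow each leg of $P\in\mathcal P$ from the root, and cut it at its first node on $P$. No leg of another path contains this node. Keep only the part of $P$ between its two cut nodes.

At each hole the shortened legs form a subtree of $\tau$. The kept paths are disjoint and meet these subtrees only at their own cut nodes, which are leaves. Each exit is a descendant of its cut node, so the cut nodes have the same cyclic order as the exits. Contract each subtree to a point. If the two cut nodes of $P$ coincide, then its exits are consecutive, and we draw $P$ as a small loop.
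\end{proof}

{\bf Loops.} The loops of $M$ at one hole form a loop system. A largest loop system can be found by dynamic programming over intervals of positions. Indeed, overlapping windows of one demand may be replaced by their union. The best system in an interval then either splits over two subintervals, or has one demand whose windows enclose all the rest. So we are done if half of the edges of $M$ are loops.

{\bf Stars.} Otherwise $M$ has $\Omega(k/R)$ non-loop edges. For some $b$, the pairs of distinct holes joined by at least $b$ and fewer than $2b$ edges account for $\Omega(k/(R\log n))$ edges. Keep only those edges, and let $h$ be the number of holes they touch. By planarity there are at most $3h$ such pairs, so $bh=\Omega(k/(R\log n))$. Let each of these $h$ holes choose one neighbour.

The algorithm labels each hole as a hub or a satellite, independently and uniformly at random. Call a satellite {\em active} if its chosen neighbour is a hub. The expected number of active satellites is $h/4$, so with probability at least $1/7$ there are at least $h/8$.

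Consider a hub chosen by $r\geq1$ active satellites. List its edges to them in window order, recording the satellite of each. By planarity the list has no subsequence $A',A'',A',A''$ with $A'\ne A''$. Such a list has at most $2r-1$ maximal runs of equal entries. So at least half of the $r$ satellites have at most three runs, and hence a run of at least $b/3$ edges. Parallel edges have opposite cyclic orders at their two ends, so this run splits into at most two bundles. Altogether we get a star system that respects the labels and has at least $h/16$ bundles of size $b'=\lceil b/6\rceil$.

The algorithm tries every $b'$ and processes the hubs in turn. At a hub it repeatedly takes a bundle of size $b'$ to an unused satellite. The span must begin after the previous span at this hub and end as early as possible. Finding such a bundle is a longest-chain computation on triples $(\text{demand},I,J)$.

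Each bundle of the system above either has its satellite used by the algorithm, or has in its span the right end of a chosen span at its hub. Otherwise it would have been preferred at some step. A chosen bundle accounts for at most one bundle in each way. So the algorithm finds at least $h/32$ bundles, of total size $\Omega(bh)$.
\end{proof}

\section{Routing the Selected Demands}\label{sec:route}

\subsection{Loop Systems}

\begin{lemma}\label{lem:loops}
Given a loop system of size $\ell$ at a hole, we can find a routing of size $\Omega(\min\{\ell,m\})$ inside its disc $D_m$.
\end{lemma}

\begin{proof}
One demand can always be routed, because the part of $G$ in $D_0$ is connected. So let $\ell\ge2$. Then all the escape paths avoid the ray. Keep $\min\{\ell,m\}$ demands and number them from $1$.

The walk $W_i$ follows one escape path of demand $i$ to its last node on $C_i$. It then follows $C_i$, avoiding the ray, to the last node on $C_i$ of the other escape path, and returns along that path. These walks have load $O(1)$.

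The annulus between $C_0$ and $C_m$ contains no selected terminal, and becomes simply connected when cut along the ray. So $W_i$ is homotopic to the curve formed by its two full escape paths and an arc just outside $C_m$ that does not pass $x_0$. No two demands alternate, so these arcs can be drawn disjointly. The walks are therefore separable, and Theorem~\ref{thm:uncross} applies.
\end{proof}

\subsection{Lanes between Holes}

Assume there are at least two holes, and let $\Sigma_0$ be the sphere minus their interiors. We use the following reduction lemma. Given marked nodes in a graph, call paths {\em element-disjoint} if they share no edge and no unmarked node.

\begin{theorem}[\cite{HO,ChS}; see also \cite{ChK}]\label{thm:reduction}
Suppose every two marked nodes are joined by $r$ element-disjoint paths, and let $e$ be an edge between two unmarked nodes. Then at least one of deleting $e$ and contracting $e$ preserves this property.
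\end{theorem}

Contract each hole to a marked node. No two marked nodes are adjacent. So by Lemma~\ref{lem:connected} and Menger's theorem, the hypothesis holds with $r=q+1$. Apply the theorem until the graph is bipartite. Then discard parallel edges and unmarked nodes of degree at most one. Each remaining unmarked node is a connected subgraph of $G$ outside the holes, which we call a {\em connector}. Connectors are disjoint, and each is attached to at least two holes. Separating two holes in the bipartite graph requires deleting more than $q$ connectors. In particular, each hole is attached to more than $q$ of them.

Represent each connector by a tree whose leaves are its attachments, one on each of its holes. The boundary of a thin neighbourhood of this tree consists of arcs between consecutive attachments. Each arc runs alongside a path of the tree, called a {\em link}. We identify the arc with its link, but regard the ends of different arcs as distinct points. The arcs form a connected plane multigraph $H$ whose vertices are the holes.

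A {\em route} is a curve in $\Sigma_0$ made of edges of $H$ and portions of hole boundaries. Its {\em thickness} is the largest number of times it traverses an edge of $H$ or passes a boundary point.

\begin{lemma}\label{lem:lanes}
We can find a spanning tree $T$ of $H$ and sets of links $L_1,\dots,L_m$, with no connector used twice among them, such that the following holds. For every $i$, each route of thickness $\theta$ with edges in $T$ is homotopic in $\Sigma_0$, with fixed ends, to a route of thickness at most $2\theta$ with edges in $L_i$.
\end{lemma}

\begin{proof}
The dual $H^*$ is bipartite. One class consists of the {\em connector faces}, which are the thin neighbourhoods above. The connectors on any cycle of $H^*$ separate two holes, so $H^*$ has girth more than $2q$.

\begin{claim}
$H^*$ has a set of edges, pairwise at distance at least $4m$, that meets every cycle.
\end{claim}
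\begin{proof}
This is the argument of \cite{OS}. Repeatedly delete nodes of degree at most one. If anything remains, it contains a possibly closed path of at least $2q/5$ edges whose inner nodes have degree two. Indeed, after suppressing nodes of degree two, a component that is not a cycle has a face with at most five edges. Select the middle edge of this path, delete it, and start again. The deletions that follow remove the whole path.

Let $e,e'$ be two closest selected edges, with $e$ selected first, and let $P$ be a shortest path between them. It contains no selected edge. No edge of $P$ is deleted while both $e$ and $e'$ are present. So when $e$ is selected, $P$ is intact and must follow the path containing $e$ to one of its ends. Hence $P$ has at least $q/5-1\ge4m$ edges.
\end{proof}

The edges of $H$ dual to the selected edges connect all holes. Let $T$ be a spanning tree among them. Take $e\in T$, and let $f$ be the end of its dual edge $e^*$ that is not a connector face. For $1\le i\le m$, let $Y_i$ be the ball of radius $2i-2$ around $f$ in $H^*-e^*$. By the girth bound, $Y_i$ induces a tree. The edges leaving it, other than $e^*$, go to distinct connector faces at distance exactly $2i-1$ from $f$.

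Glue the faces in $Y_i$ along the edges of this tree. The result is a disc whose boundary consists of $e$, the links dual to the other leaving edges, and the portions of hole boundaries on these faces. So $e$ is homotopic to the rest of this boundary, which we call the $i$th {\em lane} of $e$. Let $L_i$ consist of the links in the $i$th lanes of all edges of $T$.

Lanes of one edge use different connectors, because these lie at different distances from $f$. Lanes of different edges use different connectors and different faces, by the claim. Replacing each edge of a route by its $i$th lane therefore adds at most $\theta$ to its thickness.
\end{proof}

\subsection{Star Systems}

\begin{lemma}\label{lem:stars}
Given a star system of size $\ell$, we can find a routing of size $\Omega(\min\{\ell,m\})$.
\end{lemma}

\begin{proof}
Keep $\min\{\ell,m\}$ demands. Number them from $1$ so that the demands of each hub are consecutive and in window order. The demands of each satellite are then consecutive too. The {\em tail} of an escape path of demand $i$ is the part after its last node on $C_i$.

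At each hole, join the exits to distinct points of $C_0$ by disjoint {\em joining arcs} in the annulus between $C_0$ and $C_m$. If the hole has at least two selected terminals, their escape paths avoid the ray, and we let the joining arcs avoid it as well. If it has only one, we let its joining arc wind so as to cancel the signed crossings of the tail with the ray.

\begin{claim}
The points chosen on the hole boundaries can be joined, demand by demand, by disjoint curves $\gamma_i$ in $\Sigma_0$, each homotopic to a route of thickness $O(1)$ with edges in $T$.
\end{claim}
\begin{proof}
Let $\Gamma$ be the boundary of a thin neighbourhood of $T$ and the holes. It follows each edge of $T$ twice and each hole boundary once. Take a thin band along $\Gamma$, and widen it at one place beside each hole so that it engulfs that hole. The result is an annulus containing all the holes.

View this annulus as a horizontal strip with its ends identified, and with tracks $1,\dots,m$ from top to bottom. Draw the holes as rectangles at different horizontal positions, each meeting exactly the tracks of its own demands. Put the chosen points of a hub on its right side, and those of a satellite on its left side. Clockwise order runs down a right side and up a left side. So, by the definition of a bundle, both points of demand $i$ can be placed on track $i$. This requires sliding each point at most once around its hole.

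Let $\gamma_i$ run rightwards along track $i$ from the hub to the satellite. It meets no other rectangle. Up to homotopy it follows part of $\Gamma$, with at most one extra turn around each hole that it passes and $O(1)$ turns at its ends.
\end{proof}

Let $\alpha_i$ be $\gamma_i$ extended at both ends by the joining arc and the escape path. The curves $\alpha_i$ are homotopic to pairwise disjoint curves. To see this, push each annulus outwards along the joining arcs. This moves the $\gamma_i$ homeomorphically out of the discs $D_m$, while the escape paths are disjoint and lie inside those discs.

We now turn $\alpha_i$ into a walk $W_i$ of $G$. All homotopies take place in $\Sigma_0$, which contains no selected terminal. First use the claim and Lemma~\ref{lem:lanes} to replace $\gamma_i$ by a route of thickness $O(1)$ with edges in $L_i$.

Next we move the boundary portions of this route to the $i$th rings. Follow each link of $L_i$ from a hole to its first node on the ring $C_i$ of that hole. These initial segments are disjoint outside the hole, so they cut the annulus between $C_0$ and $C_i$ into sectors. Remove them from the route, and replace each passage along the inner side of a sector by a passage along its outer side. Leaving aside the two ends of the route, each ring edge is then used $O(1)$ times.

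Consider one end. The remaining piece starts at the last node of the escape path on $C_i$. It follows the tail, the joining arc, a portion of $C_0$, and the initial segment of the first link, and it ends on $C_i$. It lies in the annulus between $C_0$ and $C_m$. So it is homotopic to a walk on $C_i$ that never reverses direction. The number of turns of this walk is, up to one, the absolute value of the piece's signed number of crossings with the ray.

The tail and the joining arc together contribute $O(1)$ to this number, and so does the portion of $C_0$. For the link, recall that more than $q>m+1$ connectors are attached to the hole, while the ray has only $m$ nodes of $G$ outside it. So some connector other than that of the link avoids the ray outside the hole. It contains a path $Q$ across the annulus. Away from $C_0$, the initial segment avoids $Q$ and $Q$ avoids the ray. Hence the segment also contributes $O(1)$.

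Thus $W_i$ consists of parts of its own escape paths, of the $i$th rings and of links in $L_i$, each traversed $O(1)$ times. A node of $G$ lies on at most one escape path, one ring and one connector. So the walks have load $O(1)$. They are separable, and Theorem~\ref{thm:uncross} applies.
\end{proof}

\section{Main Approximation Argument}\label{sec:main}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Apply Lemma~\ref{lem:light}. In the first outcome return the splitting set, and in the second return any one path. In the third, run the following trial.

Sample the cells and compute the holes. Form three routings: by Lemma~\ref{lem:sweep} in all maximal sets $Z_c$, by Lemma~\ref{lem:loops} for the loop systems found in Lemma~\ref{lem:select}, and by Lemma~\ref{lem:stars} for the star system found there. The first two are valid because the maximal sets $Z_c$ are disjoint. Keep the largest, or a single path if that is better.

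A single path suffices if $\OPT\le4q+2$. Otherwise Lemma~\ref{lem:good} shows that, with probability at least $1/2$, one of two cases holds. In the first, $\OPT/4$ optimal paths lie inside maximal sets $Z_c$, and Lemma~\ref{lem:sweep} gives $\Omega(\OPT/R)$ paths. In the second, the hypothesis of Lemma~\ref{lem:select} holds with $k\ge\OPT/4$. Then, with probability at least $1/7$, Lemma~\ref{lem:loops} or Lemma~\ref{lem:stars} gives $\Omega(\min\{m,\OPT/(R\log n)\})$ paths. We return the best of $O(\log n)$ trials.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sqrt}]
We try every $m\le n$ and keep the best routing, which is nonempty if $\OPT\geq1$. It suffices to find $\Omega(m)$ paths when $\OPT\ge CmR\log n$ for a large constant $C$, since $mR\log n=O(m^2\log^2n)$.

Apply Proposition~\ref{prop:main}, with the same $R$, to each component that contains a demand. Whenever it returns a splitting set, delete that set and start again. Each deletion increases the number of components containing a demand. If this number reaches $m$, route one demand in each.

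Otherwise we delete at most $m(2R+1)\le\OPT/2$ nodes. The optima $k_1,k_2,\dots$ of the remaining components then sum to at least $\OPT/2$. The union of their routings has size
\[
\Omega\Bigl(\sum_j\min\Bigl\{m,\frac{k_j}{R\log n}\Bigr\}\Bigr)=\Omega(m).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
Theorem~\ref{thm:sqrt} provides some $L=O(\log^2 n)$ with the following property. If its algorithm finds $a$ paths in a subgraph, then the optimum of that subgraph is at most $La^2$. With high probability this holds in all the calls below.

Compute a rooted binary tree decomposition of $G$ with bags of size at most $\beta=O(w)$ \cite{ST}. Put $p=\lceil\sqrt{\beta/L}\rceil$. For a tree node $u$, let $G_u$ be the subgraph induced by the undeleted nodes in the bags of its subtree. Run the algorithm on every $G_u$. If it finds at least $p$ paths in some $G_u$, take a lowest such $u$, keep those paths, delete $V(G_u)$, and repeat.

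Each child of $u$ has optimum at most $L(p-1)^2\le\beta$. A path of the current graph that meets $G_u$ either meets the bag of $u$ or lies in the subgraph of a child. So the step lowers the optimum by at most $3\beta\le3\sqrt{\beta L}\,p$.

When no such $u$ exists, the algorithm finds $a\le p-1$ paths in the remaining graph, and we keep these too. The remaining optimum is at most $La^2\le\sqrt{\beta L}\,a$. The ratio is therefore at most $3\sqrt{\beta L}=O(\sqrt w\log n)$. Planar graphs have $w=O(\sqrt n)$, which gives $O(n^{1/4}\log n)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ChK} C. Chekuri and N. Korula. A graph reduction step preserving element-connectivity and packing Steiner trees and forests. {\em SIAM J. Discrete Math.} 28, 2014.
\bibitem{CNPS} C. Chekuri, G. Naves, J. Poremba and F. B. Shepherd. Uncrossed multiflows and applications to disjoint paths. arXiv preprint, 2025.
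\bibitem{ChS} J. Cheriyan and M. R. Salavatipour. Packing element-disjoint Steiner trees. {\em ACM Trans. Algorithms} 3, 2007.
\bibitem{CK} J. Chuzhoy and D. H. K. Kim. On approximating node-disjoint paths in grids. {\em APPROX}, 2015.
\bibitem{CKL} J. Chuzhoy, D. H. K. Kim and S. Li. Improved approximation for node-disjoint paths in planar graphs. {\em STOC}, 2016. arXiv:1603.05520.
\bibitem{CKN} J. Chuzhoy, D. H. K. Kim and R. Nimavat. Almost polynomial hardness of node-disjoint paths in grids. {\em Theory of Computing} 17(6), 2021.
\bibitem{CKN2} J. Chuzhoy, D. H. K. Kim and R. Nimavat. Improved approximation algorithm for node-disjoint paths in grid graphs with sources on grid boundary. arXiv:1805.09956, 2018.
\bibitem{CS} K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. {\em Discrete Comput. Geom.} 4, 1989.
\bibitem{CuS} M. Cutler and Y. Shiloach. Permutation layout. {\em Networks} 8, 1978.
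\bibitem{Fil} A. Filtser. On strong diameter padded decompositions. {\em APPROX}, 2019. arXiv:1906.09783.
\bibitem{FP} J. Fox and J. Pach. Touching strings. Manuscript, 2012; cited from \cite{CNPS}.
\bibitem{HS} J. Hass and P. Scott. Intersections of curves on surfaces. {\em Israel J. Math.} 51, 1985.
\bibitem{HO} H. R. Hind and O. Oellermann. Menger-type results for three or more vertices. {\em Congr. Numer.} 113, 1996.
\bibitem{KS} S. G. Kolliopoulos and C. Stein. Approximating disjoint-path problems using packing integer programs. {\em Math. Program.} 99, 2004.
\bibitem{MPX} G. L. Miller, R. Peng and S. C. Xu. Parallel graph decompositions using random shifts. {\em SPAA}, 2013.
\bibitem{OS} S. Oveis Gharan and A. Saberi. The asymmetric traveling salesman problem on graphs with bounded genus. {\em SODA}, 2011.
\bibitem{PW} J. Pach and R. Wenger. Embedding planar graphs at fixed vertex locations. {\em Graphs Combin.} 17, 2001.
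\bibitem{RS7} N. Robertson and P. D. Seymour. Graph minors. VII. Disjoint paths on a surface. {\em J. Combin. Theory Ser. B} 45, 1988.
\bibitem{RS10} N. Robertson and P. D. Seymour. Graph minors. X. Obstructions to tree-decomposition. {\em J. Combin. Theory Ser. B} 52, 1991.
\bibitem{STV} N. Schlomberg, H. Thiele and J. Vygen. Packing cycles in planar and bounded-genus graphs. {\em SODA}, 2023.
\bibitem{ST} P. D. Seymour and R. Thomas. Call routing and the ratcatcher. {\em Combinatorica} 14, 1994.
\bibitem{Sp} F. C. R. Spieksma. On the approximability of an interval scheduling problem. {\em J. Scheduling} 2, 1999.
\end{thebibliography}

\end{document}
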